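\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\h}{\mathfrak h}
\newcommand{\D}{\mathcal D}
\newcommand{\T}{\mathcal T}
\newcommand{\1}{\mathbf 1}
\newcommand{\vep}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cc}{{}^\circ}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}

\title{\bf Bound states of four two-dimensional bosons\\
at and below double criticality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine when four identical bosons in the plane, with bounded
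finite-range forces and no bound subsystem, have infinitely many bound states.
This happens if and only if the pairs and the triples are both critical. In
that case the energies satisfy
$E_n=-\exp\{-\frac{2}{27}(\pi n+\theta+o(1))^2\}$ for a constant $\theta$.
This proves the semi-super Efimov law predicted by Nishida, together with the
convergence of its phase. We also construct a smooth pair potential that
produces such a spectrum with no three-body force. Parts of the proofs
resemble the use of logarithmic energies and asymptotic recursions in
Chen's work on planar additive functionals.

\medskip
\noindent\emph{Keywords:} Efimov effect; Schr\"odinger operators; zero-energy
resonances; logarithmic energy; eigenvalue asymptotics.

\smallskip
\noindent\emph{Mathematics Subject Classification (2020):} 81Q10, 81V70,
35P20, 35J10.
\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

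A few-body system with short-range forces can have infinitely many bound states
even though none of its subsystems is bound. Efimov \cite{Ef} predicted this
for three particles in $\R^3$. Yafaev \cite{Ya} gave the first proof, and
Sobolev \cite{So} and Tamura \cite{Ta} found the asymptotic number of levels.
Four bosons in $\R^3$ do not show the effect \cite{G13}. In the plane, where
Brownian motion is recurrent, logarithmically small interactions can be
decisive, and new laws appear. One example is the super Efimov effect of three
fermions \cite{NMS,G14}.

Our subject is four identical bosons in the plane. For $n\in\{2,3,4\}$, let
$\X_n$ be the Euclidean space of $z=(z_1,\dots,z_n)\in(\R^2)^n$ with
$\sum_i z_i=0$. For a pair $e=\{i,k\}$ with $i<k$, the vector
$r_e=(z_i-z_k)/\sqrt2$ consists of two orthonormal coordinates on $\X_n$. For
$z\in\X_4$, let $x_j\in\X_3$ be obtained by deleting $z_j$ and recentring, and
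let $y_j=2z_j/\sqrt3$. Then $z\mapsto(x_j,y_j)$ is an isometry onto
$\X_3\times\R^2\cong\R^4\times\R^2$. The Hamiltonians on $L^2(\X_n)$ are
\begin{equation}\label{def:H}
\begin{gathered}
H_2=-\Delta+V(r),\qquad H_3=-\Delta+\sum_eV(r_e)+W(x),\\
H_4=-\Delta+\sum_eV(r_e)+\sum_{j=1}^4W(x_j).
\end{gathered}
\end{equation}
{\bf Throughout, $V$ and $W$ are real, bounded and measurable, $V$ is radial
and vanishes for $|r|>1$, $W$ is permutation invariant with compact support,
and $H_2\geq0$, $H_3\geq0$.} By the HVZ theorem, the essential spectrum of
$H_4$ is then $[0,\infty)$. Its negative eigenvalues give the growing modes in
the exponential moments of a collision functional of four planar Brownian
motions.

Two notions of criticality are needed.
\begin{itemize}
\item Since $H_2\geq 0$, the regular radial solution of $\Delta f=Vf$ can be
taken positive. For $|r|\geq1$ it equals $\alpha+\beta\log|r|$, with
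$\alpha>0$ and $\beta\geq0$. The pair is {\bf critical} if $\beta=0$ and
{\bf subcritical} if $\beta>0$. In particular, $V=0$ is critical.
\item The triple is {\bf subcritical} if $H_3\geq c(1+|x|^2)^{-1}$ for some
$c>0$, and {\bf critical} otherwise.
\end{itemize}
We speak of {\bf double criticality} when both are critical.

For $V=0$ and a critical triple, Nishida \cite{Ni} predicted infinitely many
bosonic bound states with
\begin{equation}\label{eq:nishida}
\log|E_n|\sim-\frac{2\pi^2}{27}\,n^2 .
\end{equation}
He named this the {\bf semi-super Efimov effect}. The closest rigorous result
known to us is that of Rau and Schulz \cite{RS}, who show that there are
infinitely many bound states when only three-body forces act and these are
critical. We know of no proof of \eqref{eq:nishida}. A second question concerns
pair forces. Barth, Bitter and Vugalter \cite{BBV} ruled out the Efimov effect
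for five or more planar particles with pair forces, under their hypotheses on
virtual levels. Their work leaves the case of four particles open. We answer
both questions for the systems in \eqref{def:H}.

Our approach has parallels in Chen's study \cite{Ch} of exponential moments of
additive functionals of one planar Brownian motion. Two of its ideas have analogues here.
The first is that a potential with zero integral acts through its
{\bf logarithmic energy}, and that this energy should be combined with the rest
of the potential into one effective interaction. (The underlying second-order
binding goes back to Simon \cite{Si}.) The second is the method of
{\bf asymptotic recursions}, in which the unknown function is replaced, on the
support of the potential, by a single number. At criticality the terms of order
one then cancel, and logarithmically small terms decide the result.

With several particles, an analogue of the first idea turns pair forces into a three-body
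force, because the energy of a sum has cross terms. An analogue of the second reduces a
six-dimensional problem to Bessel's equation. We work with quadratic
forms, whereas \cite{Ch} works with Green's functions. We also use three
classical devices: Jastrow's product \cite{Ja}, Dyson's lemma \cite{Dy,LY}, and
the conical partitions of unity of Vugalter and Zhislin \cite{VZ}.

The main theorems are as follows.
\begin{itemize}
\item At double criticality, Theorem~\ref{thm:law} shows that
\[
\sqrt{\tfrac{27}{2}\log|E_n|^{-1}}-\pi n
\]
converges to a finite limit. This implies \eqref{eq:nishida}, and it determines
the eigenvalue counting function up to a bounded remainder.
\item In every other case, Theorem~\ref{thm:finite} shows that $H_4$ has
finitely many negative eigenvalues. Thus a subcritical pair force, however
weak, removes the effect even when the triple is tuned to criticality.
\item Theorem~\ref{thm:pair} constructs a doubly critical system with a smooth
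$V$ and $W=0$. Hence pair forces alone can produce an Efimov effect for four
planar particles.
\end{itemize}
We do not treat potentials of infinite range or unequal masses. It would be of
interest to classify the systems of distinguishable particles in which only
some of the pairs are critical.

\medskip
\noindent{\bf Remainder of this paper.} Section~\ref{sec:main} states the
theorems and the estimates behind them. Section~\ref{sec:three} deals with three
particles. Sections~\ref{sec:closure} and~\ref{sec:finite} treat four particles
at and below double criticality, respectively.

\medskip
\noindent{\bf Frequently used notation.} We write $\la x\ra=(1+|x|^2)^{1/2}$,
and $Z=\la z\ra$ on $\X_4$. Positive constants $c,C$ may depend on $V$ and $W$
and may change from line to line, and $A\asymp B$ means $cB\leq A\leq CB$.
Functions are real, $H^1_c$ is the space of compactly supported $H^1$
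functions, and $(\psi,H\psi)$ denotes a quadratic form. \emph{Symmetric} means
invariant under permutations of the particles. We often use the ground state
representation
\begin{equation}\label{eq:gsr}
(\Theta u,H\Theta u)=\int\Theta^2|\nabla u|^2+\int\Theta\,(H\Theta)\,u^2,
\qquad u\in H^1_c,
\end{equation}
for positive $\Theta\in C^1$ with locally bounded Laplacian. We also use the
following consequence of the discreteness of the Neumann spectrum: for every
ball $B$ and $\vep>0$,
\begin{equation}\label{eq:codim}
\int_Bu^2\leq\vep\int_B|\nabla u|^2
\quad\text{on a subspace of $H^1_c$ of finite codimension.}
\end{equation}

\section{Statement of main theorems}\label{sec:main}

\subsection{Elimination of the pair forces}\label{sec:elim}

We first record some geometry. The linear maps involved below are injective, so
\begin{equation}\label{eq:geo}
\begin{gathered}
|x_j|+|x_l|\geq c|z|\quad(j\neq l),\qquad
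|x_j|+|r_e|\geq c|z|\quad(j\in e)\qquad\text{on }\X_4,\\
|r_e|+|r_{e'}|\geq c|x|\quad(e\neq e')\qquad\text{on }\X_3 .
\end{gathered}
\end{equation}
If $x_j=0$ and $l\neq j$, then $y_l=-y_j/3$. Hence
\begin{equation}\label{eq:89}
|x_l|^2=\tfrac89|y_j|^2\quad\text{when }x_j=0 .
\end{equation}
Fix $\tau_0\in(0,\frac12]$ smaller than a quarter of the constant in
\eqref{eq:geo}. The cones $\mathcal C_j=\{|x_j|\leq\tau_0|z|\}$ then meet only
at the origin.

The pair is subcritical exactly when the radial solution is positive on the
closed unit disc and has a positive derivative at radius $1$. These conditions
survive small bounded radial changes of $V$ in that disc. For a subcritical
pair, let $\lambda_*$ be the largest $\lambda$ such that
$H_2-\lambda\1_{\{|r|\leq1\}}\geq0$. For a critical pair, let $\lambda_*=0$. In
both cases $V_0=V-\lambda_*\1_{\{|r|\leq1\}}$ is critical.

From now on, $f$ is the positive radial solution of $\Delta f=V_0f$ with $f=1$
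for $|r|\geq1$. On $\X_n$, put
\[
F_n=\prod_ef(r_e),\qquad P_n=\lambda_*\sum_e\1_{\{|r_e|\leq1\}} .
\]
The functions $F_n$ are Lipschitz and satisfy $F_n\asymp1$. On $\X_3$, define
\begin{equation}\label{def:U}
U=W-\sum_{e\neq e'}\nabla[\log f(r_e)]\cdot\nabla[\log f(r_{e'})],
\end{equation}
where the sum is over ordered pairs $(e,e')$. By \eqref{eq:geo}, $U$ is bounded
and supported in a ball $\{|x|\leq a\}$, with $a\geq1$. We write
$\T_n=\bigcup_e\{|r_e|\leq a\}\subset\X_n$.

On $\X_4$, the gradients belonging to two disjoint pairs are orthogonal, and
two overlapping pairs lie in exactly one triple. Therefore
$H_3F_3=(U+P_3)F_3$ and $H_4F_4=(\sum_jU(x_j)+P_4)F_4$. By \eqref{eq:gsr},
$(F_ng,H_nF_ng)=\h_n(g)$, where
\begin{equation}\label{def:h}
\begin{aligned}
\h_3(g)&=\int F_3^2\big[|\nabla g|^2+(U+P_3)g^2\big],\\
\h_4(g)&=\int F_4^2\Big[|\nabla g|^2+\Big(\sum_jU(x_j)+P_4\Big)g^2\Big].
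\end{aligned}
\end{equation}
So a critical pair force leaves behind only a bounded weight and a three-body
force of finite range.

Let $\D$ be the completion of $C_c^\infty(\X_3)$ in the norm
$\|g\|_\D^2=\int F_3^2(|\nabla g|^2+P_3g^2)$. Hardy's inequality in $\R^4$ gives
$\int g^2/|x|^2\leq C\|g\|_\D^2$. The next two statements are proved in
Section~\ref{sec:three}.

\begin{lem}\label{lem:triple}
{\rm(1$\cc$)} The triple is subcritical if and only if
$\h_3(g)\geq c\|g\|_\D^2$ on $\D$ for some $c>0$.

\noindent{\rm(2$\cc$)} If the triple is critical, the kernel of $\h_3$ in $\D$
is spanned by a positive symmetric function $\phi\in C^1$, and
$H_3(F_3\phi)=0$. With $\ell(g)=\int_{|x|\leq1}g\big/\int_{|x|\leq1}\phi$,
\begin{equation}\label{eq:gap}
\h_3(g)\geq c\int|x|^{-2}\,|g-\ell(g)\phi|^2,\qquad g\in\D .
\end{equation}
\end{lem}

\begin{prop}\label{prop:phi}
Suppose that the triple is critical.

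\noindent{\rm(1$\cc$)} If the pair is critical, then $\phi\asymp\la x\ra^{-2}$
and $|\nabla\phi|\leq C\la x\ra^{-3}$. Moreover, $\phi$ can be normalized so
that
\begin{equation}\label{eq:phi}
\phi(x)=|x|^{-2}+O(|x|^{-3})\ \text{ as }|x|\to\infty,\qquad
\int F_3^2U\phi=-4\pi^2 .
\end{equation}

\noindent{\rm(2$\cc$)} If the pair is subcritical, then for all large $\rho$,
\begin{equation}\label{eq:decay}
\int_{\mathbb S^3}\phi(\rho\hat x)^2\dd\hat x\leq C\rho^{-4}(\log\rho)^{-4}.
\end{equation}
In particular, $0$ is an eigenvalue of $H_3$.
\end{prop}

\subsection{Doubly critical systems}\label{sec:double}

At double criticality we have $P_n=0$. We use the normalization
\eqref{eq:phi} and set
\begin{equation}\label{def:Psi}
m=F_3^2\phi^2,\qquad\omega=F_3^2U\phi,\qquad
\Psi=F_4\sum_{j=1}^4\phi(x_j)\asymp\sum_{j=1}^4\la x_j\ra^{-2}.
\end{equation}
The difference $m-|x|^{-4}$ is $O(|x|^{-5})$ off $\T_3$ and $O(|x|^{-4})$ on
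$\T_3$, so it is integrable at infinity. Hence
\begin{equation}\label{eq:mass}
\int_{|x|\leq S}m=2\pi^2\log S+O(1),\qquad S\geq1 .
\end{equation}

Here is the mechanism, in informal terms. Write a four-body state as $\Psi u$,
and consider the support of $U(x_l)$ at a large distance $|y_l|=e^t$. The
interaction of $U(x_l)$ with $\phi(x_l)$ is of order one, but it cancels
exactly because the triple is critical. By \eqref{eq:89}, the other three terms
of $\Psi$ are nearly constant there, with sum $\frac{27}{8}|y_l|^{-2}$.
Replacing $u$ by a number on this support and using $\int\omega=-4\pi^2$, we
are left with the potential $-\frac{27}{2}\pi^2|y_l|^{-2}$. It acts on the mass
$2\pi^2t$ from \eqref{eq:mass}. The closed equation is thus
\[
(th')'+\tfrac{27}{4}h=0,
\]
whose solutions oscillate with phase $\sqrt{27t}$.

Let $N(E)$ be the number of eigenvalues below $E<0$ of $H_4$ on symmetric
functions, counted with multiplicity.

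\begin{thm}[Semi-super Efimov law]\label{thm:law}
At double criticality, the restriction of $H_4$ to symmetric functions has
infinitely many negative eigenvalues $E_1\leq E_2\leq\cdots$. There is
$\theta=\theta(V,W)\in\R$ such that
\begin{equation}\label{eq:law}
\lim_{n\to\infty}\Big(\sqrt{\tfrac{27}{2}\log|E_n|^{-1}}-\pi n\Big)=\theta .
\end{equation}
Consequently $\log(E_n/E_{n+1})\sim4\pi^2n/27$, and as $E\nearrow0$,
\[
N(E)=\frac1\pi\sqrt{\tfrac{27}{2}\log|E|^{-1}}+O(1).
\]
\end{thm}

The proof rests on three estimates, established in Section~\ref{sec:closure}.

\begin{prop}\label{prop:three}
At double criticality, there are constants $C_0,t_0>0$ such that the following
hold.

\noindent{\rm(1$\cc$)} If $T\geq t_0$, then
$N(-e^{-2T})\leq\sqrt{27T}/\pi+C_0$.

\noindent{\rm(2$\cc$)} Let $t_1\geq t_0$ and $k\in\mathbb N$, and suppose that
$\sqrt{27T}\geq\sqrt{27t_1}+\pi k+C_0t_1^{-1/4}$. Then $H_4+e^{-2T}$ is negative
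definite on a $k$-dimensional space of symmetric $H^1_c$ functions that vanish
on $\{|z|\leq e^{t_1}\}$.

\noindent{\rm(3$\cc$)} If $R\geq e^{t_0}$ and $\psi\in H^1(\X_4)$ vanishes on
$\{|z|\leq R\}$, then $(\psi,H_4\psi)\geq-C_0R^{-2}\|\psi\|^2$.
\end{prop}

\begin{proof}[End of the proof of Theorem~\ref{thm:law}]
By (2$\cc$), there are infinitely many eigenvalues. Write $E_n=-e^{-2T_n}$ and
$s_n=\sqrt{27T_n}$, so that $T_n\to\infty$. By (1$\cc$), the sequence
$s_n-\pi n$ is bounded below. We show that it is almost decreasing.

Let $n$ be large and $R=Ke^{T_n}$, with a constant $K\geq2$. Take smooth radial
functions with $\chi_1^2+\chi_2^2=1$ and $|\nabla\chi_i|\leq C/R$, such that
$\chi_2=0$ on $\{|z|\leq R/2\}$ and $\chi_1=0$ on $\{|z|\geq R\}$. Let $\psi$
be in the span of the first $n$ eigenfunctions. The IMS localization formula
and (3$\cc$) give
\begin{align*}
(\chi_1\psi,H_4\chi_1\psi)
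&=(\psi,H_4\psi)-(\chi_2\psi,H_4\chi_2\psi)
+\int(|\nabla\chi_1|^2+|\nabla\chi_2|^2)\psi^2\\
&\leq(E_n+CR^{-2})\|\psi\|^2\leq\tfrac12E_n\|\psi\|^2,
\end{align*}
if $K$ is large enough, independently of $n$. So the functions $\chi_1\psi$ form
an $n$-dimensional space on which $H_4\leq E_n/2$.

Now apply (2$\cc$) with $t_1=\log R$ and with equality in the condition on $T$.
Since $e^{-2T}<R^{-2}\leq|E_n|/2$, the form of $H_4+e^{-2T}$ is negative
definite on both spaces. One space is supported in $\{|z|\leq R\}$ and the
other in $\{|z|\geq R\}$, so the form is negative definite on their direct sum.
By the min--max principle, $T_{n+k}\leq T$. That is,
\[
s_{n+k}-\pi(n+k)\leq s_n-\pi n+CT_n^{-1/4}\qquad\text{for all }k\geq1 .
\]
Letting $k\to\infty$ and then $n\to\infty$, we find that the upper limit of
$s_n-\pi n$ is finite and does not exceed the lower limit. This proves
\eqref{eq:law}, and the other assertions follow from it.
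\end{proof}

\subsection{Systems below double criticality}

The next theorem is proved in Section~\ref{sec:finite}. When the triple is
critical, the reason for it is the factor $(\log\rho)^{-4}$ in
\eqref{eq:decay}. This makes the residual attraction smaller than the planar
Hardy potential $(2|y|\log|y|)^{-2}$.

\begin{thm}\label{thm:finite}
If the pair or the triple is subcritical, then $H_4$ has finitely many negative
eigenvalues on $L^2(\X_4)$, counted with multiplicity.
\end{thm}

\subsection{Pair forces alone}

Let $\gamma\in C^\infty(\R^2)$ be radial and supported in the unit disc.
Suppose that it attains its maximum only at $0$, and that
$\gamma(r)=\gamma(0)-|r|^2$ near $0$. The function $\Delta\gamma$ has zero
integral, and its logarithmic energy is
\[
\frac1{2\pi}\iint\Delta\gamma(r)\,\log\frac1{|r-r'|}\,\Delta\gamma(r')
\dd r\dd r'=\int|\nabla\gamma|^2 .
\]
In parallel with the first idea from \cite{Ch}, we offset the attraction due to
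$s\Delta\gamma$ by a repulsion whose integral equals its energy:
\begin{equation}\label{def:Vs}
V_s=s\Delta\gamma+s^2|\nabla\gamma|^2,\qquad W=0 .
\end{equation}
For two particles the cancellation is exact, since $f=e^{s\gamma}$ solves
$\Delta f=V_sf$. For three particles, the cross terms \eqref{def:U} remain.
That three planar bosons can bind while two do not has been studied in the
physics literature; see \cite{VFJZ}.

\begin{thm}\label{thm:pair}
For the system \eqref{def:Vs}, the pair is critical for every $s>0$. There is
$s_*\in(0,\infty)$ such that $H_3\geq0$ for $0<s\leq s_*$, and the triple is
subcritical for $s<s_*$ and critical for $s=s_*$. Hence $H_4$ has finitely many
negative eigenvalues for $s<s_*$, and \eqref{eq:law} holds for $s=s_*$.
\end{thm}

\section{Three particles at zero energy}\label{sec:three}

\subsection{The zero-energy solution}

\begin{proof}[Proof of Lemma~\ref{lem:triple}]
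By Hardy's inequality and Rellich's theorem, $\int F_3^2Ug^2$ is a compact form
on $\D$. So $\h_3\geq0$ is a compact perturbation of $\|\cdot\|_\D^2$, and it
is coercive on every closed complement of its kernel. If the kernel is trivial,
Hardy's inequality shows that the triple is subcritical. If the kernel contains
$g\neq0$, approximating $g$ by test functions shows that the triple is
critical. This proves (1$\cc$).

If $g\neq 0$ is in the kernel, so is $|g|$. Hence $|g|$ is a weak solution of
\begin{equation}\label{eq:zero}
\dv(F_3^2\nabla\phi)=F_3^2(U+P_3)\phi .
\end{equation}
By Harnack's inequality and interior regularity \cite[Chapters 8 and 9]{GT}, it
is strictly positive and belongs to $W^{2,p}_{\rm loc}$ for all $p<\infty$.
Thus no nonzero element of the kernel vanishes anywhere. The kernel is
therefore one-dimensional, and its positive generator is symmetric. Finally,
$\{\ell=0\}$ is a closed complement of the kernel and
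$\h_3(g)=\h_3(g-\ell(g)\phi)$, which gives \eqref{eq:gap}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phi} {\rm(1$\cc$)}]
Here $P_3=0$, so the right-hand side of \eqref{eq:zero} is bounded with compact
support.

\step1 Since $F_3\asymp1$, the operator $-\dv F_3^2\nabla$ on $\R^4$ has a
Green's function $G(x,x')\asymp|x-x'|^{-2}$ \cite{LSW}. Solutions in $\D$ are
unique, so $\phi=-G(F_3^2U\phi)$, and hence $\phi\leq C\la x\ra^{-2}$. The
maximum principle on $\{|x|>a\}$ gives $\phi\geq cG(\cdot,0)$ there. Thus
$\phi\asymp\la x\ra^{-2}$.

\step2 We prove the gradient bound. Let $|x|$ be large and $S=c_1|x|$, with
$c_1$ small. If $|r_e|\geq S/4$ for all $e$, then $\phi$ is harmonic in a ball
of radius $S/8$ around $x$, and the bound is classical.

Otherwise, use orthonormal coordinates $(r,\xi)\in\R^2\times\R^2$ with $r=r_e$,
and let $x=(r_0,\xi_0)$ with $|r_0|<S/4$. By \eqref{eq:geo}, on
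$\{|r|<2S,\ |\xi-\xi_0|<2S\}$ the equation is $\dv(f(r)^2\nabla\phi)=0$. The
$\xi$-derivatives of $\phi$ solve the same equation. Caccioppoli's inequality
and the local boundedness of solutions then give
$|\nabla_\xi^k\phi|\leq CS^{-2-k}$ for $k=1,2$ on
$\{|r|\leq S,\ |\xi-\xi_0|\leq S\}$. So for fixed $\xi$, on the disc
$B_S=\{|r|<S\}$,
\[
\dv_r(f^2\nabla_r\phi)=\sigma,\qquad|\sigma|\leq CS^{-4}.
\]
Let $\phi_0$ solve $\Delta_r\phi_0=\sigma$ in $B_S$, with $\phi_0=\phi$ on
$\partial B_S$. Then $|\nabla_r\phi_0|\leq CS^{-3}$ on $B_{S/2}$, and
\[
\dv_r\big(f^2\nabla_r(\phi-\phi_0)\big)=-\dv_r\big((f^2-1)\nabla_r\phi_0\big).
\]
Test this equation with $\phi-\phi_0$. As $f^2-1$ is supported in the unit
disc, we get $\|\nabla_r(\phi-\phi_0)\|_{L^2(B_S)}\leq CS^{-3}$. Hence
$\nabla_r\phi$ has $L^2$ norm at most $CS^{-3}$ on the unit disc around $r_0$.
The interior $W^{2,p}$ estimate on that disc yields
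$|\nabla_r\phi(x)|\leq CS^{-3}$.

\step3 Rewrite \eqref{eq:zero} as a recursion in terms of the free Green's
function $G_0=(4\pi^2|x|^2)^{-1}$:
\[
\phi=-G_0*(F_3^2U\phi)+G_0*\dv\big((F_3^2-1)\nabla\phi\big).
\]
The first term is $A|x|^{-2}+O(|x|^{-3})$, where $4\pi^2A=-\int F_3^2U\phi$. By
Step~2, the second is bounded by
$C\int_{\T_3}|x-x'|^{-3}\la x'\ra^{-3}\dd x'$. Since $\T_3$ is a bounded
neighbourhood of three two-dimensional planes, we have
$\sup_x\int_{\T_3}|x-x'|^{-3}\dd x'<\infty$. Splitting the integral according to
whether $|x'|\geq|x|/2$, we see that the second term is $O(|x|^{-3})$. Step~1
gives $A>0$, and we normalize $A=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:phi} {\rm(2$\cc$)}]
Let $\Lambda(\rho)$ be the lowest eigenvalue of
$-\Delta_{\mathbb S^3}+\rho^2\sum_eV(\rho r_e)$ on $\mathbb S^3$.

\step1 We show that $\Lambda(\rho)\geq5/\log\rho$ for large $\rho$. Choose
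$\eta\in(0,\frac1{20}]$ so that $V/(1-2\eta)$ is still subcritical. Let
$\tilde f$ be its positive radial solution, equal to $\alpha+\beta\log|r|$ for
$|r|\geq1$, with $\beta>0$. Choose $s_0\in(0,\sqrt\eta\,]$ so that the three
sets $\{|r_e|\leq s_0\}\subset\mathbb S^3$ are disjoint.

On each of these sets, use coordinates
$(se^{i\vartheta},\sqrt{1-s^2}\,e^{i\vartheta'})$ with $s=|r_e|$. The surface
measure is $s\dd s\dd\vartheta\dd\vartheta'$, and
$(1-\eta)|\nabla g|^2\geq(1-\eta)(1-s^2)g_s^2\geq(1-2\eta)g_s^2$. Let
$b\in[s_0/2,s_0]$. Substituting $g=\tilde f(\rho s)\tilde g$ on $[0,b]$ and
integrating by parts gives Dyson's bound
\[
\int_0^{s_0}\big[(1-2\eta)g_s^2+\rho^2V(\rho s)g^2\big]s\dd s
\geq\frac{(1-2\eta)\beta}{\alpha+\beta\log(\rho b)}\,g(b)^2
\geq\frac{1-2\eta}{\log\rho+C}\,g(b)^2 .
\]
Average over $b$, integrate over the angles and sum over $e$. The operator is
then bounded below by
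\[
-\eta\Delta_{\mathbb S^3}+\frac{1-2\eta}{\log\rho+C}\,Y,
\]
where $Y\geq0$ is a fixed bounded function with $\int_{\mathbb S^3}Y=12\pi^2$.
Since $|\mathbb S^3|=2\pi^2$, first-order perturbation theory gives
$\Lambda(\rho)\geq6(1-2\eta)/\log\rho-O((\log\rho)^{-2})$. This proves the
claim.

\step2 Let $\Theta=F_3\phi$, and let $h(t)>0$ be the norm of $\Theta(e^t\,\cdot)$
in $L^2(\mathbb S^3)$. The Cauchy--Schwarz inequality gives
$hh''\geq(\Theta,\partial_t^2\Theta)_{L^2(\mathbb S^3)}$. Together with
$H_3\Theta=0$ and Step~1, this yields
\[
h''+2h'\geq\frac5t\,h\qquad\text{for almost all large }t .
\]
The function $h_0=e^{-2t}t^{-2}$ satisfies
$h_0''+2h_0'=(4/t+6/t^2)h_0\leq5h_0/t$ for $t\geq6$. Also
$\liminf_{t\to\infty}h(t)=0$, because $\Theta/|x|\in L^2$. The maximum principle
now gives $h\leq Ch_0$ for large $t$, which is \eqref{eq:decay}.
\end{proof}

\subsection{Tuning the pair potential}

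\begin{proof}[Proof of Theorem~\ref{thm:pair}]
The solution $f=e^{s\gamma}$ is positive and equals $1$ for $|r|\geq1$. So
$H_2\geq0$ and the pair is critical. With $\Gamma=\sum_e\gamma(r_e)$, we have
\[
F_3=e^{s\Gamma},\qquad
U=-s^2\Big(|\nabla\Gamma|^2-\sum_e|\nabla\gamma(r_e)|^2\Big).
\]
The form $\h_3$ therefore depends continuously on $s$, in the norm of bounded
forms on $\dot H^1(\R^4)$. At $s=0$ it is the Dirichlet integral.

Since $\sum_e|r_e|^2=\frac32|x|^2$, on a small ball $\{|x|\leq\vep\}$ we have
$\Gamma=3\gamma(0)-\frac32|x|^2$ and $U=-3s^2|x|^2$. Off this ball,
$2\Gamma\leq6\gamma(0)-c$. For a fixed $g\in C_c^\infty$ equal to $1$ on the
ball,
\[
e^{-6s\gamma(0)}\h_3(g)
=-3s^2\int_{|x|\leq\vep}|x|^2e^{-3s|x|^2}\dd x+O(s^2e^{-cs}).
\]
The first term is of order $-1/s$, so $\h_3(g)<0$ for large $s$.

Let $s_*$ be the infimum of those $s>0$ for which $\h_3$ is not coercive.
Coercivity is an open condition, so $0<s_*<\infty$, and at $s_*$ the form is
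nonnegative but not coercive. Lemma~\ref{lem:triple} (1$\cc$) gives the
assertions on the triple. The last sentence of the theorem follows from
Theorems~\ref{thm:law} and~\ref{thm:finite}, whose proofs do not use the present
one.
\end{proof}

\section{Asymptotic closure for four particles}\label{sec:closure}

In this section we prove Proposition~\ref{prop:three}. {\bf The pair and the
triple are both assumed to be critical}, and we use the notation
\eqref{def:Psi}.

\subsection{Closure on the support of the three-body force}

\begin{lem}\label{lem:HPsi}
It holds that
\[
\Psi H_4\Psi=\frac{27}{8}\sum_{l=1}^4\la y_l\ra^{-2}\omega(x_l)+\mathcal R,
\qquad|\mathcal R|\leq C\Psi Z^{-3}\1_{\T_4}.
\]
\end{lem}

\begin{proof}
Write $\phi_j=\phi(x_j)$. We have
$F_4^{-1}H_4(F_4g)=-\Delta g-2\nabla\log F_4\cdot\nabla g+\sum_lU(x_l)g$. For
$g=\phi_j$, the terms internal to the $j$th triple cancel by \eqref{eq:zero},
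and
\[
F_4^{-1}H_4(F_4\phi_j)=\sum_{l\neq j}U(x_l)\phi_j
-2\sum_{e\ni j}\nabla[\log f(r_e)]\cdot\nabla\phi_j .
\]
Each term of the last sum is supported where $|r_e|\leq1$. There
$\la x_j\ra\geq cZ$ by \eqref{eq:geo}, so the term is $O(Z^{-3})$ by
Proposition~\ref{prop:phi} (1$\cc$).

Next, let $|x_l|\leq a$, which implies $z\in\T_4$, and let $|z|$ be large. Then
$F_4=F_3(x_l)$ and $\Psi\asymp1$. By \eqref{eq:89} and \eqref{eq:phi},
\[
\sum_{j\neq l}\phi_j=\tfrac{27}{8}\la y_l\ra^{-2}+O(Z^{-3}),\qquad
\sum_j\phi_j=\phi_l+O(Z^{-2}).
\]
This proves the lemma for large $|z|$. For bounded $|z|$, all terms are bounded
and supported in $\T_4$.
\end{proof}

The remainder $\mathcal R$ is controlled by two Hardy inequalities.

\begin{lem}\label{lem:hardy}
For all $u\in H^1_c(\X_4)$,
\begin{equation}\label{eq:hardy}
\int_{\T_4}\Psi Z^{-11/4}u^2
\leq C\int\Psi^2Z^{-1/4}|\nabla u|^2+C\int_{|z|\leq C}u^2 .
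\end{equation}
\end{lem}

\begin{proof}
On $\R^2$ we have $\dv(r\la r\ra^{-3/2})\geq\frac12\la r\ra^{-3/2}$. Integration
by parts and the Cauchy--Schwarz inequality give
$\int\la r\ra^{-3/2}g^2\leq16\int\la r\ra^{1/2}|\nabla g|^2$. Apply this in the
variable $r_e$ to $g=\la x_j\ra^{-1}Z^{-11/8}u$, and integrate over the other
variables. Since $\la r_e\ra\leq Z$ and $\la x_j\ra\leq Z$, we obtain
\begin{equation}\label{eq:h1}
\int_{|r_e|\leq a}\la x_j\ra^{-2}Z^{-11/4}u^2
\leq C\int\la x_j\ra^{-4}\big(Z^{-1/4}|\nabla u|^2+Z^{-9/4}u^2\big).
\end{equation}

To bound the last term, write $(x,y)=(x_j,y_j)$ and
$\varpi=\la x\ra^{-4}Z^{-9/4}$. Take a smooth $\chi$ that vanishes on $[0,10]$,
equals $1$ near infinity, and satisfies $0\leq s\chi'(s)\leq\frac1{25}$. The
vector field $b=\varpi\cdot(\chi(|x|)x,\,y)$ satisfies $|b|\leq Z\varpi$ and
\[
\frac{\dv b}{\varpi}=|x|\chi'+\frac{4\chi}{\la x\ra^2}+2
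-\frac94\,\frac{\chi|x|^2+|y|^2}{Z^2}.
\]
The first two terms are each at most $\frac1{25}$, and the last fraction tends
to $1$ as $|z|\to\infty$. So $\dv b\leq-\varpi/8$ outside a ball, and
\begin{align*}
\frac18\int\varpi u^2&\leq2\int u\,b\cdot\nabla u+C\int_{|z|\leq C}u^2\\
&\leq\frac1{16}\int\varpi u^2+16\int\varpi Z^2|\nabla u|^2
+C\int_{|z|\leq C}u^2 .
\end{align*}
Insert this in \eqref{eq:h1} and sum over $j$ and $e$.
\end{proof}

We can now replace $u$ by a number on the support of each $U(x_l)$. Let
$\bar u_l(y)$ be the mean of $u$ over $\{|x_l|\leq a\}$ at $y_l=y$.

\begin{prop}\label{prop:closure}
There is a constant $K$ such that for all $u\in H^1_c(\X_4)$,
\begin{equation}\label{eq:closure}
\begin{aligned}
(\Psi u,H_4\Psi u)\geq{}&\int\big(1-\tfrac12Z^{-1/4}\big)\Psi^2|\nabla u|^2\\
&-\frac{27\pi^2}{2}\sum_{l=1}^4\int\frac{\bar u_l(y)^2}{\la y\ra^2}\dd y
-K\int_{|z|\leq K}u^2 .
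\end{aligned}
\end{equation}
\end{prop}

\begin{proof}
Fix $l$ and $y=y_l$, and let $\|\cdot\|$ be the norm of $L^2(\{|x_l|\leq a\})$.
Since $\int\omega=-4\pi^2$, Poincar\'e's inequality gives, for every $\vep>0$,
\[
\Big|\int\omega u^2\dd x_l+4\pi^2\bar u_l^2\Big|
\leq C\|u-\bar u_l\|\,\|u\|
\leq\vep\la y\ra\|\nabla u\|^2+C_\vep\la y\ra^{-1}\|u\|^2 .
\]
On $\{|x_l|\leq a\}$ we have $\Psi\asymp1$ and $\la y\ra\asymp Z$. Choose $\vep$
small, and use \eqref{eq:gsr} and Lemma~\ref{lem:HPsi}. The form then differs
from $\int\Psi^2|\nabla u|^2$ plus the second term on the right of
\eqref{eq:closure} by at most
\[
\frac14\int Z^{-1}\Psi^2|\nabla u|^2+C\int_{\T_4}\Psi Z^{-3}u^2 .
\]
For any $L>1$, the last integral is at most
$L^{-1/4}\int_{\T_4}\Psi Z^{-11/4}u^2+C\int_{|z|\leq L}u^2$. Taking $L$ large
and applying \eqref{eq:hardy} completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three} {\rm(3$\cc$)}]
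By density, we may take $\psi=\Psi u$ with $u\in H^1_c$. If $R>K$, the last term
of \eqref{eq:closure} vanishes. Also
\[
\int\la y\ra^{-2}\bar u_l^2\dd y\leq C\int_{|x_l|\leq a}Z^{-2}\Psi^2u^2
\leq CR^{-2}\|\psi\|^2 .\qedhere
\]
\end{proof}

\subsection{The one-dimensional problem}

Define
\[
p_\pm(t)=t\pm t^{1/4},\qquad q_\pm(t)=\tfrac{27}{4}(1\mp t^{-1}).
\]
Let $\mathcal N_\pm(t_1,t_2)$ be the largest dimension of a subspace of
$H^1_0(t_1,t_2)$ on which $\int(p_\pm h'^2-q_\pm h^2)\dd t$ is negative definite.

\begin{lem}\label{lem:sturm}
Let $t_1$ be large, $t_2>t_1$ and $\Sigma=\sqrt{27t_2}-\sqrt{27t_1}$. Then
$\mathcal N_\pm\leq\Sigma/\pi+1$. Moreover, there is a constant $C$ such that
$\mathcal N_\pm\geq k$ whenever $\Sigma\geq\pi k+Ct_1^{-1/4}$.
\end{lem}

\begin{proof}
Drop the signs. By Sturm's oscillation theorem, $\mathcal N$ is the number of
zeros in $(t_1,t_2)$ of a nontrivial solution of $(ph')'+qh=0$ with $h(t_1)=0$.
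Put $\sigma=\int_{t_1}^t\sqrt{q/p}$ and $g=(pq)^{1/4}h$. Then
\[
g_{\sigma\sigma}+(1-Y)g=0,\qquad
Y=(pq)^{-1/4}\partial_\sigma^2(pq)^{1/4}=O(t^{-1}).
\]
Since $\sqrt{q/p}=\sqrt{27/(4t)}\,(1+O(t^{-3/4}))$, we have
$\sigma(t_2)=\Sigma+O(t_1^{-1/4})$ and $\int|Y|\dd\sigma=O(t_1^{-1/2})$,
uniformly in $t_2$. The Pr\"ufer angle, defined by $\tan\vartheta=g/g_\sigma$
and $\vartheta(0)=0$, satisfies $\vartheta_\sigma=1-Y\sin^2\vartheta>0$. Its
final value is therefore $\Sigma+O(t_1^{-1/4})$. The zeros of $g$ are the points
where $\vartheta\in\pi\mathbb Z$.
\end{proof}

\subsection{Counting the bound states}

\begin{proof}[Proof of Proposition~\ref{prop:three} {\rm(2$\cc$)}]
Parametrize the sphere $\{|z|=R\}$ by $x_j$ and the polar angle $\vartheta$ of
$y_j$. Its surface measure is exactly $R\dd x_j\dd\vartheta$, on $|x_j|\leq R$.
By \eqref{eq:geo}, on this sphere,
\[
F_4^2\phi_j^2=m(x_j)+O(R^{-4}),\qquad
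\phi_j\phi_l\leq CR^{-2}(\phi_j+\phi_l)\quad(j\neq l).
\]
With \eqref{eq:mass}, these estimates give
\begin{equation}\label{eq:s1}
\int_{|z|=R}\Psi^2=16\pi^3R\,\big(\log R+O(1)\big).
\end{equation}

Next, the integral of $\la x_j\ra^{-2}$ over $\{|z|=R,\ |r_e|\leq a\}$ is
$O(R\log R)$. If $j\notin e$, this follows from the parametrization. If $j\in e$,
the set has measure $O(R^3)$, and $\la x_j\ra\geq cR$ on it. Hence, by
Lemma~\ref{lem:HPsi},
\begin{equation}\label{eq:s2}
\int_{|z|=R}\Psi H_4\Psi=-108\pi^3R^{-1}+O(R^{-2}\log R).
\end{equation}

Take $t_2=T-2\log T$, $h\in H^1_0(t_1,t_2)$, and the symmetric function
$\psi=\Psi\,h(\log|z|)$. By \eqref{eq:gsr}, \eqref{eq:s1} and \eqref{eq:s2},
\begin{align*}
\frac{(\psi,(H_4+e^{-2T})\psi)}{16\pi^3}
&\leq\int\Big[(t+C)h'^2
-\Big(\frac{27}{4}-Cte^{-t}-(t+C)e^{2(t-T)}\Big)h^2\Big]\dd t\\
&\leq\int(p_+h'^2-q_+h^2)\dd t .
\end{align*}
The last inequality holds for large $t_1$, because
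$e^{2(t-T)}\leq T^{-4}\leq t^{-4}$ on $(t_1,t_2)$. Finally,
$\sqrt{27T}-\sqrt{27t_2}\leq CT^{-1/4}\leq Ct_1^{-1/4}$. So for $C_0$ large we
have $t_2>t_1$, and Lemma~\ref{lem:sturm} provides the required space.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:three} {\rm(1$\cc$)}]
Let $u\in H^1_c$ be symmetric. The four channels then contribute equally, so we
write $(x,y)$ for $(x_l,y_l)$ and $\bar u$ for $\bar u_l$. For $t=\log|y|$
large, put $S=|y|/t^2$ and
\[
D_x=\int_{|x|\leq S}m|\nabla_xu|^2\dd x,\qquad
D_y=\int_{|x|\leq S}m|\nabla_yu|^2\dd x .
\]
Steps~1 and~2 are estimates for fixed $y$.

\step1 We claim that
\begin{equation}\label{eq:fibre}
\int_{|x|\leq S}m\,|u-\bar u|^2\dd x\leq CS^2D_x .
\end{equation}
Let $g=u-\bar u$. Along each ray, integration by parts gives
\[
\int_a^Sg^2\rho^{-3}\dd\rho\leq a^{-2}g(a)^2+\int_a^Sg_\rho^2\rho^{-1}\dd\rho .
\]
Integrate over the directions, and use the trace and Poincar\'e inequalities on
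$\{|x|\leq a\}$. The result is
$\int_{|x|\leq S}\la x\ra^{-6}g^2\leq C\int_{|x|\leq S}\la x\ra^{-4}|\nabla_xg|^2$.
This implies \eqref{eq:fibre}, since $m\asymp\la x\ra^{-4}$.

\step2 We pass from $\bar u$ to an average that carries almost all of the mass.
Let $\chi$ be smooth and nonincreasing, equal to $1$ on $[0,\frac12]$ and to $0$
on $[1,\infty)$. Set
\[
M(y)=\int m\,\chi(|x|/S)\dd x,\qquad
\nu(x,y)=\frac{m\,\chi(|x|/S)}{M(y)},\qquad
\tilde u(y)=\int\nu u\dd x .
\]
By \eqref{eq:mass}, $M=2\pi^2(t-2\log t)+O(1)$. Also $|\nabla M|\leq C/|y|$, and
so $|\nabla_y\nu|\leq Cm\1_{\{|x|\leq S\}}/(|y|M)$.

Jensen's inequality and \eqref{eq:fibre} give
$|\tilde u-\bar u|^2\leq CS^2D_x/M\leq C|y|^2t^{-5}D_x$. Hence
\begin{equation}\label{eq:pot}
|y|^{-2}\bar u^2\leq(1+t^{-1})|y|^{-2}\tilde u^2+Ct^{-4}D_x .
\end{equation}
Since $\int\nabla_y\nu\dd x=0$, we have
\[
\nabla\tilde u=\int\nu\,\nabla_yu\dd x+\int(u-\bar u)\nabla_y\nu\dd x .
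\]
By the Cauchy--Schwarz inequality and \eqref{eq:fibre}, the squares of these
two terms are at most $D_y/M$ and $Ct^{-4}D_x/M$. Therefore
\begin{equation}\label{eq:kin}
M|\nabla\tilde u|^2\leq(1+t^{-1})D_y+Ct^{-3}D_x .
\end{equation}
For large $t$ we have $(1-2/t)M\geq2\pi^2p_-$, and we always have
$(1-2/t)(1+1/t)\leq1-1/t$. So \eqref{eq:pot} and \eqref{eq:kin} imply, for
$t\geq t_0$ with $t_0$ large,
\begin{equation}\label{eq:channel}
(1-t^{-1})(D_x+D_y)-\frac{27\pi^2}{2}\frac{\bar u^2}{|y|^2}
\geq2\pi^2\Big(p_-|\nabla\tilde u|^2-q_-\frac{\tilde u^2}{|y|^2}\Big).
\end{equation}
In addition, $\int_{|x|\leq S}mu^2\dd x\geq M\tilde u^2\geq2\pi^2\tilde u^2$.

\step3 Take $t_0$ large. The four regions $\{|y_l|>e^{t_0},\ |x_l|\leq S\}$ lie
in the respective cones $\mathcal C_l$, so they are disjoint. On them,
$\Psi^2\geq m(x_l)$ and $Z^{-1/4}\leq1/t$.

In \eqref{eq:closure}, the last term and the part $|y|\leq e^{t_0}$ of the second
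term are bounded by $C\int_Bu^2$, for a fixed ball $B$. By \eqref{eq:codim}, this
is at most $\frac12\int Z^{-1/4}\Psi^2|\nabla u|^2$ on a subspace $\mathcal L$
whose codimension is finite and independent of $T$. For $u\in\mathcal L$, we
discard the nonnegative contributions from outside the four regions and use
\eqref{eq:channel}. In the coordinates $y=e^{t+i\vartheta}$, we obtain
\[
\frac{(\Psi u,(H_4+e^{-2T})\Psi u)}{8\pi^2}
\geq\int_{t_0}^\infty\!\!\int_0^{2\pi}
\big[p_-(\tilde u_t^2+\tilde u_\vartheta^2)
-(q_--e^{2(t-T)})\tilde u^2\big]\dd\vartheta\dd t .
\]
Since $p_-\geq q_-$, the nonconstant Fourier modes in $\vartheta$ contribute
nonnegatively. So does the range $t\geq T+2$. Consequently, if the left-hand
side is negative, the angular mean $h$ of $\tilde u$ satisfies
\[
\int_{t_0}^{T+2}(p_-h'^2-q_-h^2)\dd t<0 .
\]
The map $u\mapsto h$ is linear, and the requirement $h(t_0)=h(T+2)=0$ costs at
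most two dimensions. As $H^1_c$ is a form core, the min--max principle gives
\[
N(-e^{-2T})\leq\operatorname{codim}\mathcal L+2+\mathcal N_-(t_0,T+2).
\]
Lemma~\ref{lem:sturm} completes the proof.
\end{proof}

\section{Finiteness below double criticality}\label{sec:finite}

\begin{proof}[Proof of Theorem~\ref{thm:finite}]
Steps~1--3 show that for some $R_0$, we have $\h_4(g)\geq0$ for all $g\in H^1_c$
supported in $\{|z|\geq R_0\}$. We first fix a small $\vep\in(0,1)$ and then
take $R_0$ large.

\step1 There are $\tau_1\in(0,\tau_0)$ and a nondecreasing Lipschitz function
$\vartheta$ on $[0,1]$, equal to $0$ on $[0,\tau_1]$ and to $\pi/2$ on
$[\tau_0,1]$, such that
\[
\vartheta'(\tau)^2\leq\vep\big(\sin^2\vartheta+\tau^{-2}\cos^2\vartheta\big).
\]
To construct it, let $\vartheta$ have slope $\sqrt\vep/2$ on
$[\tau_0/2,\tau_0]$. Below $\tau_0/2$, solve
$\vartheta'=\sqrt\vep\,\tau^{-1}\cos\vartheta$ backwards until $\vartheta=0$.
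This happens at some $\tau_1>0$, because $\int_0\tau^{-1}\dd\tau$ diverges.

Put $\chi_j=\cos\vartheta(|x_j|/|z|)$ for $1\leq j\leq4$, and
$\chi_0=(1-\sum_{j\geq1}\chi_j^2)^{1/2}$. Let $g_j=\chi_jg$ and
$A_j=\{\tau_1|z|\leq|x_j|\leq\tau_0|z|\}$. Since
$|\nabla(|x_j|/|z|)|\leq1/|z|$, the IMS formula gives
\begin{equation}\label{eq:ims}
\h_4(g)\geq\Big[\h_4(g_0)-C\vep\int\frac{g_0^2}{|z|^2}\Big]
+\sum_{j=1}^4\Big[\h_4(g_j)-C\vep\int_{A_j}\frac{g_j^2}{|x_j|^2}\Big],
\end{equation}
with $C$ independent of $\vep$.

\step2 If $\tau_1R_0>a$, every $U(x_j)$ vanishes on the support of $g_0$. Hence
$\h_4(g_0)\geq c\int|\nabla g_0|^2$, with $c$ independent of $\vep$. By Hardy's
inequality in $\R^6$, the first bracket in \eqref{eq:ims} is nonnegative for
small $\vep$.

\step3 Let $j\geq1$ and $(x,y)=(x_j,y_j)$. The function $g_j$ is supported in
$\mathcal C_j$. For large $R_0$, we have $F_4=F_3(x)$ on its support, and
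$U(x_l)=0$ there for $l\neq j$. Hence
\begin{equation}\label{eq:cone}
\h_4(g_j)\geq\int\h_3(g_j(\cdot,y))\dd y+c\int|\nabla_yg_j|^2 .
\end{equation}
If the triple is subcritical, then by Lemma~\ref{lem:triple} (1$\cc$) and
Hardy's inequality, the $j$th bracket in \eqref{eq:ims} is nonnegative for small
$\vep$.

It remains to treat a critical triple with a subcritical pair. Write
$g_j=L(y)\phi(x)+g'$, where $L(y)=\ell(g_j(\cdot,y))$. Then $L$ vanishes for
$|y|\leq R_0-1$. On $A_j$ we have $\tau_1|y|\leq|x|\leq|y|$, so \eqref{eq:decay}
gives
\[
\int_{A_j}\frac{g_j^2}{|x|^2}\leq2\int\frac{g'^2}{|x|^2}
+C_\vep\int\frac{L(y)^2}{|y|^2(\log|y|)^4}\dd y .
\]
After multiplication by $C\vep$ with $\vep$ small, the first term is absorbed
by the first term of \eqref{eq:cone}, because of \eqref{eq:gap}. For the second
term, we use the planar Hardy inequality for functions vanishing on the unit
disc:
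\[
\frac14\int\frac{L^2}{|y|^2(\log|y|)^2}\dd y\leq\int|\nabla L|^2\dd y
\leq C\int|\nabla_yg_j|^2 .
\]
For $R_0$ large, the second term is therefore absorbed by the second term of
\eqref{eq:cone}. This proves that $\h_4(g)\geq0$.

\step4 Let $B=\{|z|\leq2R_0\}$. The potential of $H_4$ is bounded, and
$H_4\geq0$ on functions supported in $\{|z|\geq R_0\}$. A radial IMS
localization therefore gives $H_4+K\1_B\geq0$ for some constant $K$. By the
Allegretto--Piepenbrink theorem \cite[Chapter 2]{CFKS}, a nonnegative
Schr\"odinger operator with bounded potential has a positive zero-energy
solution. Let $\Theta$ be such a solution for $H_4+K\1_B$. By \eqref{eq:gsr},
\[
(\Theta u,H_4\Theta u)=\int\Theta^2|\nabla u|^2-K\int_B\Theta^2u^2 .
\]
By \eqref{eq:codim}, this is nonnegative on a subspace of finite codimension.
The theorem follows from the min--max principle.
\end{proof}

\section{AI disclosure}

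This paper was written by an AI system. The literature on the Efimov effect,
and \cite{BBV,Ni,RS} in particular, is described from memory, so the statements
about what was previously known hold only to the best of that knowledge. No
proof relies on those descriptions.

\end{document}
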